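\documentclass[12pt]{amsart}
\usepackage{latexsym, amssymb, amsmath}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\it Proof:}\hspace{2ex}}
\newcommand{\epfv}{\hspace{1em}$\Box$\vspace{1em}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cNsf}{{{\mathcal N}Sym}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\tr}{{\mathsf t}}
\DeclareMathOperator{\cost}{cost}

\title[The Least Number of Stages of Runge-Kutta Methods]
{An Asymptotic Formula for the Least Number of Stages of
Explicit Runge-Kutta Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

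\begin{document}

\begin{abstract}
In this paper, we prove that the least number of stages of an explicit
Runge-Kutta method of order $p$ is asymptotic to
$\frac{\sqrt2}{3}p^{3/2}$. The upper bound is attained with real
coefficients. The lower bound holds even for diagonally implicit methods
with complex coefficients and repeated nodes. Both bounds are obtained by
passing from rooted trees to linear differential equations.
For continuous explicit methods, the least number of stages is shown to be
asymptotic to $\frac23p^{3/2}$.
\end{abstract}

\maketitle

\section{\bf Introduction}\label{S1}

Let $A=(a_{ij})$ be an $s\times s$ matrix and $b$ a column vector of length
$s$. The {\it Runge-Kutta method} $(A,b)$ with $s$ {\it stages} advances the
solution of $y'=f(y)$, $y(0)=y_0$, by a step of size $h$ through
\begin{align}\label{RK}
F_i=f\Big(y_0+h\sum_j a_{ij}F_j\Big),\qquad y_1=y_0+h\sum_i b_iF_i .
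\end{align}
It is {\it explicit} if $A$ is strictly lower triangular, and
{\it diagonally implicit} if $A$ is lower triangular. It has {\it order} $p$
if the error of $y_1$ is $O(h^{p+1})$ for all smooth systems. We denote by
$s(p)$ the least number of stages of a real explicit method of order $p$.

The problem of finding $s(p)$ goes back to the work of J. C. Butcher in the
1960s. The values for $p\le 8$ are $1,2,3,4,6,7,9,11$, and $s(p)\ge p+3$ for
$p\ge8$ (see \cite{B65}, \cite{B85} and the account in \cite{St}). For large
$p$, the best published lower bound that we know of, \cite{B75}, exceeds $p$
by a term of logarithmic size. In the other direction, Gragg's extrapolation
gives $s(p)\le p^2/4+1$ for even $p$ (see \cite[\S II.9]{HNW}). For a method
of order $10$ with $15$ stages, see \cite{St}. For recent constructions in
arbitrary order, see \cite{HH}. To our knowledge, all published families use
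at least quadratically many stages.

The order conditions are indexed by rooted trees, and their number grows
exponentially with $p$. W. Zhao \cite{Z} showed that the generating function
of all rooted trees in the Grossman-Larson Hopf algebra belongs to a
noncommutative symmetric system. In particular, it satisfies a {\it linear}
equation $g'(t)=m(t)g(t)$. Calculations with trees can therefore be made once
in the free algebra $\cNsf$ of noncommutative symmetric functions \cite{G-T}
and then be specialized.

In this paper, a similar linear equation appears in the stage problem. It turns out that the
universal linear equation over $\cNsf$ needs asymptotically as many stages as
all nonlinear equations together. That equation involves only integration and
multiplication by $t$, and the number of stages it needs can be found by
linear algebra. Our main result (see Theorem \ref{Main}) is
\begin{align}\label{main-eq}
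\lim_{p\to\infty}\frac{s(p)}{p^{3/2}}=\frac{\sqrt2}{3}.
\end{align}
More precisely, we construct real explicit methods with at most
$\frac{\sqrt2}{3}p^{3/2}+O(p^{5/4})$ stages, and we show that no complex
diagonally implicit methods achieve a smaller constant. The same arguments
give the constant $2/3$ for continuous explicit methods (see Corollary
\ref{Cont}), whose barriers in low orders were studied in \cite{OZ}.

The paper is organized in the following way. In Section \ref{S2}, we recall
the order conditions, extract those of the universal linear equation, and
introduce the modules used afterwards. In Section \ref{S3}, we prove a rank
estimate, Proposition \ref{Key}, which is the technical core of the lower
bound. In Section \ref{S4}, we derive the lower bound. In Section \ref{S5},
we construct the methods and complete the proof of Eq.\,(\ref{main-eq}).

Finally, we record the ideas that we borrow. Filtrations of the stage
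space by the sizes of trees, and duals of methods, are used in \cite{Kh} and
\cite{St}. Counting stages by two orthogonal subspaces is used in
\cite{BKSS}. The relation $ca-ac=a^2$ defines the Jordan plane, for whose
representations see \cite{I}. Lemma \ref{Kron} adapts Kronecker's reduction
of matrix pencils. Doubling the accuracy by linearization is Newton's method
for power series, as in \cite{BK}.

\section{\bf The Order Conditions and the Universal Linear Equation}\label{S2}

In this section, we first recall Butcher's theorem and single out the order
conditions that come from $\cNsf$. We then define the modules in terms of
which both bounds will be proved.

\vskip2mm
{\bf Notation:} Let $P_n$ be the space of polynomials in $t$ of degree at most
$n$, and set $\cJ\phi(t)=\int_0^t\phi$. For a method $(A,b)$, let $\one$ be
the vector of ones and $C$ the diagonal matrix with diagonal $A\one$. The
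entries of $A\one$ are the {\it nodes}. A rooted tree $T$ has $v(T)$ vertices
and $\alpha(T)$ automorphisms, and $B_+(T_1,\dots,T_l)$ is the tree whose
root has branches $T_1,\dots,T_l$. For the singleton we set $\Phi_\circ=\one$
and $\phi_\circ=1$. For $T=B_+(T_1,\dots,T_l)$ we set
\[
\Phi_T=\prod_i A\Phi_{T_i},\qquad \phi_T=\prod_i\cJ\phi_{T_i},
\]
where vectors are multiplied entry by entry.

\begin{theo}[{\cite{B63}; see also \cite[\S II.2]{HNW}}]\label{Butcher}
Let $f:\bR^d\to\bR^d$ be a polynomial map and let $y'(t)=hf(y(t))$,
$y(0)=y_0$. As formal power series in $h$,
\[
F_i=\sum_T\frac{h^{v(T)-1}}{\alpha(T)}(\Phi_T)_i\,f_T,\qquad
f(y(t))=\sum_T\frac{h^{v(T)-1}}{\alpha(T)}\phi_T(t)\,f_T .
\]
Here the elementary differentials $f_T$ are linearly independent as functions
of $(d,f,y_0)$. The method has order $p$ iff
\begin{align}\label{trees}
b^\tr\Phi_T=\int_0^1\phi_T\qquad\text{whenever } v(T)\le p.
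\end{align}
\end{theo}

For complex methods we take Eq.\,(\ref{trees}) as the definition of order.

In the notation of \cite{Z}, the algebra $\cNsf$ is freely generated by
elements $\Xi_m$ of weight $m\ge1$. The generating function $\sigma(t)$ of
the complete symmetric functions is the solution of
\begin{align}\label{universal}
\sigma'(t)=\xi(t)\sigma(t),\qquad \sigma(0)=1,\qquad
\xi(t)=\sum_{m\ge1}t^{m-1}\Xi_m .
\end{align}
Let $w=c^{m_1-1}ac^{m_2-1}\cdots ac^{m_l-1}$, a word in two letters $a,c$.
The coefficient of $\Xi_{m_1}\cdots\Xi_{m_l}$ in $\sigma(1)$ is
$\int_0^1w(\cJ,t)1$, and one step of the method replaces it by
$b^\tr w(A,C)\one$. So part $(a)$ below says that the method solves
Eq.\,(\ref{universal}) correctly up to weight $p$.

We will use the symmetric form
$\langle\phi,\psi\rangle=\int_0^1\phi(t)\psi(1-t)\,dt$. It satisfies
\begin{align}\label{adjoint}
\langle\cJ\phi,\psi\rangle=\langle\phi,\cJ\psi\rangle,\qquad
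\langle t\phi,\psi\rangle=\langle\phi,(1-t)\psi\rangle .
\end{align}

\begin{lemma}\label{words}
Let $(A,b)$ have order $p$ and let $w$ be a word of length $|w|<p$. Then

$(a)$ $b^\tr w(A,C)\one=\int_0^1w(\cJ,t)1$;

$(b)$ $\one^\tr w(A^\tr,1-C)b=\int_0^1w(\cJ,t)1$.
\end{lemma}

\pf Let $a$ act on trees by $B_+$, and let $c$ attach a leaf to the root.
Then $T=w(\circ)$ has $|w|+1$ vertices, $\Phi_T=w(A,C)\one$ and
$\phi_T=w(\cJ,t)1$. This gives $(a)$. If $\tilde w$ is the reversed word,
then by $(a)$ the left side of $(b)$ equals
$\langle\tilde w(\cJ,1-t)1,1\rangle$. Now apply Eq.\,(\ref{adjoint}).
\epfv

From now on, $I=[n_0,n_1]$ denotes an interval of integers. Its {\it length}
is $|I|=n_1-n_0$.

\begin{defi}
A {\em module} $M$ on $I$ is a family of finite-dimensional spaces $M_n$
$(n\in I)$ with linear maps $a,c,z:M_n\to M_{n+1}$ such that, wherever the
compositions are defined,
\[
za=az,\qquad zc=cz,\qquad ca-ac=a^2 .
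\]
We set $\Delta M=\dim M_{n_1}-\dim M_{n_0}$. For $k\le|I|$, we let $r_k(M)$
be the largest rank of the maps $a^k:M_n\to M_{n+k}$.
\end{defi}

The basic example is $P_I=(P_n)_{n\in I}$, where $a=\cJ$, $c=t$ and $z$ is
the inclusion. The {\it dual} $M^*$ has the space $(M_n)^*$ in degree $-n$,
and its maps $a,c,z$ are the transposes of $a,z-c,z$. In any module,
\begin{align}\label{comm}
ca^k=a^kc+ka^{k+1}.
\end{align}
Hence $\ker a^k$ is a submodule on $[n_0,n_1-k]$, and $a^kM$ is a submodule
on $[n_0+k,n_1]$. For any submodule $M'$, we also have
\begin{align}\label{subadd}
r_{k+l}(M)\le r_k(M/M')+r_l(M').
\end{align}

\begin{lemma}\label{Jordan}
Let $A$ and $C$ be complex square matrices with $CA-AC=A^2$. If $C$ is
diagonalizable, then $A^2=0$.
\end{lemma}

\pf By Eq.\,(\ref{comm}), $A^k$ has trace zero for all $k\ge2$, so $A$ is
nilpotent. Hence $(\operatorname{ad}C)^kA=k!A^{k+1}$ vanishes for large $k$.
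Since $\operatorname{ad}C$ is diagonalizable, $(\operatorname{ad}C)A=0$.
\epfv

\section{\bf Frames and a Rank Estimate for Their Modules}\label{S3}

In this section, we work over $\bC$. We first introduce frames, which model
the subspaces of the stage space spanned by words of bounded length. We then
extend Lemma \ref{Jordan} to them: if a frame grows by fewer than about $k$
dimensions per degree, then $a^{k+1}$ has bounded rank on its module.

\begin{defi}
A {\em frame} on $I$ consists of a finite-dimensional space $U$, operators
$A,C$ on $U$, and subspaces $Q_n\subseteq V_n\subseteq U$ $(n\in I)$ such that

$(a)$ $A$ and $C$ preserve a complete flag of $U$, and $C$ is diagonalizable;

$(b)$ each of $1,A,C$ maps $V_n$ into $V_{n+1}$ and $Q_n$ into $Q_{n+1}$;

$(c)$ $CA-AC-A^2$ maps $V_n$ into $Q_{n+2}$.

\noindent Its {\em module} is $X_n=V_n/Q_n$, with $a,c,z$ induced by $A,C,1$.
Its {\em growth} is $\gamma=\gamma_V+\gamma_Q$, where
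$\gamma_V=\dim V_{n_1}/V_{n_0}$ and $\gamma_Q=\dim Q_{n_1}/Q_{n_0}$.
\end{defi}

The following properties are immediate. ``Invariant'' means invariant under
both $A$ and $C$.

\begin{enumerate}
\item[(F1)] A frame restricts to any subinterval $I'$. The growth
$\gamma(I')$ is non-negative and additive under subdivision.

\item[(F2)] An invariant subspace $U'$ gives frames in $U'$ and in $U/U'$, by
taking intersections and images. Their modules are a submodule $X'$ and the
quotient $X/X'$. Their growths add up to $\gamma$.

\item[(F3)] Let $Y_n=W_n/Q_n$ be a submodule of $X$. Then $Y$ is the module
of the frame $(W_n,Q_n)$, of growth $\gamma-\Delta(X/Y)$. Likewise, $X/Y$ is
the module of the frame $(V_n,W_n)$, of growth $\gamma+\Delta Y$.

\item[(F4)] The operators $A^\tr$, $1-C^\tr$ and the subspaces
$V_{-n}^\perp\subseteq Q_{-n}^\perp$ form a frame in $U^*$ with module $X^*$
and growth $\gamma$.

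\item[(F5)] Each map $z^j:X_n\to X_{n+j}$ has kernel of dimension at most
$\gamma_Q$ and cokernel of dimension at most $\gamma_V$. Hence the ranks of
$a^k$ in any two degrees differ by at most $\gamma$.
\end{enumerate}

\begin{lemma}\label{split}
Any frame with $|I|\ge2$ has an invariant subspace $U'$ and a degree $n$,
with $n,n+2\in I$, such that

$(a)$ $V_n\cap U'=V_{n+1}\cap U'$ and $r_2(X')\le\gamma$;

$(b)$ either $U'=U$, or the frame in $U/U'$ has growth at most
$\gamma-|I|+3$.
\end{lemma}

\pf In an invariant complete flag, let $U'$ be the largest member for which
some $n$ satisfies
\[
V_n\cap U'=V_{n+1}\cap U'\quad\text{and}\quad Q_{n+1}\cap U'=Q_{n+2}\cap U'.
\]
The zero subspace qualifies, so $U'$ exists. The two displayed spaces are
invariant, and Lemma \ref{Jordan} applies to their quotient. So $a^2X'_n=0$,
and (F5) gives $(a)$.

If $U'\ne U$, the next member of the flag violates one of the two equalities
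for each of the $|I|-1$ values of $n$. Its growth is therefore at least
$|I|-1$. A frame in a one-dimensional space has growth at most $2$. So the
growth in $U'$ is at least $|I|-3$, which gives $(b)$.
\epfv

We call a module $Y$ {\it free at $n$} if every non-zero linear combination
of $c,z:Y_n\to Y_{n+1}$ is injective. In this case,
\begin{align}\label{strict}
Y_n\ne0\quad\Longrightarrow\quad\dim Y_{n+1}>\dim Y_n,
\end{align}
for otherwise $z$ would be bijective and $z^{-1}c$ would have an eigenvector.

\begin{lemma}\label{Kron}
Let $X$ be a module on $I$ with $a^N=0$, and let $n_0\le m<n_1$. There is a
submodule $T$ such that

$(a)$ $X/T$ is free at every $n\le m$;

$(b)$ for all but finitely many $\lambda\in\bC$, the map
$c-\lambda z:T_n\to T_{n+1}$ is onto for every $n\ge m+N$.
\end{lemma}

\pf Suppose that $0\ne x\in X_n$, with $n\le m$, is killed by a non-zero
combination of $c$ and $z$. Let $u=c-\lambda z$ be not proportional to this
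combination. Then $c^jz^lx$ is a multiple of $u^{j+l}x$. By
Eq.\,(\ref{comm}), the submodule generated by $x$ is spanned by the elements
$a^iu^jx$ with $i<N$, and
\[
u(a^iu^jx)=a^iu^{j+1}x+i\,a^{i+1}u^jx .
\]
By descending induction on $i$, this submodule satisfies $(b)$. We factor it
out and repeat until $(a)$ holds. Property $(b)$ is preserved under
extensions.
\epfv

Now we can prove the main result of this section. Note that the bound does
not depend on the dimensions of $U$ and $X_n$.

\begin{propo}\label{Key}
For each $k\ge1$ there are a positive integer $\kappa_k$ and numbers
$\Gamma(k,L)$ with the following property. If a frame on an interval of
length $L$ has growth $\gamma\le kL-\kappa_k$, then
$r_{k+1}(X)\le\Gamma(k,L)$.
\end{propo}

\pf We write $O(1)$ for quantities bounded in terms of $k$ and $L$; thus
$\gamma=O(1)$. By (F5), it is enough to bound the rank of $a^{k+1}$ in one
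degree.

We use induction on $k$. For $k=1$, take $\kappa_1=4$. Then Lemma
\ref{split} forces $U'=U$, and we are done. For $k\ge2$, set
\begin{align*}
N&=k+2, & \kappa&=\max\{kN,\kappa_1,\dots,\kappa_{k-1}\},\\
\kappa'&=\kappa+3+k^2, & \kappa_k&=3\kappa'+7kN .
\end{align*}
Any interval $I'$ with $\gamma(I')\le k|I'|-\kappa$ has length at least $N$,
so all the ranks used below are defined.

\vskip2mm
{\it Step 1: a bound with one more power of $a$.} Suppose
$\gamma\le kL-\kappa-3$, and take $U'$ from Lemma \ref{split}. Either
$X/X'=0$, or the induction hypothesis for $k-1$ applies to it. So, using
Eq.\,(\ref{subadd}),
\begin{align}\label{crude}
r_k(X/X')=O(1)\qquad\text{and}\qquad r_N(X)=O(1).
\end{align}

{\it Step 2: the regular case.} We claim that $r_{k+1}(X)=O(1)$ for every
frame such that $\gamma\le kL-\kappa'$, $a^N=0$ on $X$, and some
$u=c-\lambda z$ is bijective in all degrees.

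Let $M=a^kX$ and $M'=X/\ker a^k$. The map $u$ is injective on $M$ and onto on
$M'$, while $a^k$ identifies $M'_n$ with $M_{n+k}$. So these spaces have
constant dimension, and $u$ is bijective on both modules. The operator
$Z=u^{-1}z$ therefore acts on their homogeneous components, and $u$
conjugates its actions in consecutive degrees. Let $\nu(M)$ and $\nu(M')$ be
the ranks of the nilpotent part of $Z$ on a component of $M$ and of $M'$.

Apply Step 1 on the interval $[n_0+k,n_1]$, and let $U'$ and $n$ be the
resulting subspace and degree. By Lemma \ref{split}, $(a)$, we have
$X'_{n+1}=zX'_n$. Since $u$ is injective, both $u$ and $z$ map $X'_n$
bijectively onto $X'_{n+1}$. Moreover, $z^{-1}u$ is induced by the action of
$C-\lambda$ on $V_n\cap U'$. So $Z$ is diagonalizable on $X'_n$. By
Eq.\,(\ref{crude}) and (F5), the $Z$-stable subspace $M_n\cap X'_n$ has
codimension $O(1)$ in $M_n$. Hence $\nu(M)=O(1)$.

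The dual frame satisfies the same hypotheses, with $1-\lambda$ in place of
$\lambda$, and $a^kX^*=(M')^*$. Hence $\nu(M')=O(1)$ as well.

On $M'$ we have $a^2=0$, so $a,c,z$ commute there. Thus the operator
$\alpha=u^{-1}a$ on $M'_{n_0}$ commutes with $Z$, and $\alpha^2=0$. By
Eq.\,(\ref{comm}), $ua^k=a^k(u+ka)$. So $a^k$ identifies the operator $Z$ of
$M_{n_0+k}$ with the operator
\[
(u+ka)^{-1}z=(1+k\alpha)^{-1}Z=Z-k\alpha Z
\]
of $M'_{n_0}$. Since $\alpha Z$ is nilpotent and commutes with $Z$, the
nilpotent parts of $Z$ and $Z-k\alpha Z$ differ by $k\alpha Z$. Therefore
$\alpha Z$ has rank at most $\nu(M)+\nu(M')$. By (F5), $Z$ has corank at most
$\gamma$, so $\alpha$ has rank $O(1)$. This is the rank of $a^{k+1}$ on
$X_{n_0}$, and the claim follows.

\vskip2mm
{\it Step 3: reduction to $a^N=0$.} Now let $\gamma\le kL-\kappa_k$. Let
$\rho_n$ be the rank of $a^N$ on $X_n$, which is $O(1)$ by Step 1. If
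$\rho_{n_1-N}\ge\rho_{n_0}$, we replace $X$ by $\ker a^N$ on $[n_0,n_1-N]$.
Otherwise, we replace it by $X/a^NX$ on $[n_0+N,n_1]$. By (F3), the growth
does not increase. The ranks of $a^{k+1}$ change by $O(1)$. So, renaming the
interval, we may assume that
\begin{align}\label{reduced}
a^N=0\qquad\text{and}\qquad\gamma\le k(L-6N)-3\kappa'.
\end{align}

{\it Step 4: free quotients.} For each $m\in[n_0,n_1-1]$, choose $T(m)$ by
Lemma \ref{Kron}. Let $m_1$ be the least $m$ with $T(m)_{n_0}=X_{n_0}$, and
set $m_1=n_1$ if there is none. We claim that $r_{k+1}(X)=O(1)$ if some
subinterval $I'$ of $[n_0+N,m_1-N]$ has $\gamma(I')\le k|I'|-\kappa$.

Let $T=T(m_1-1)$ and $Y=X/T$. Then $Y_{n_0}\ne0$, and $Y$ is free at all
$n<m_1$. Let $l\ge1$ be least with $a^lY_{n_0}=0$. The cokernel bound in (F5)
passes to $Y$, so $r_l(Y)\le\gamma$.

On $[n_0,m_1-N]$, let $K^i$ be the kernel of $a^i$ on $Y$. For $i<N$, the map
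$a^i$ embeds $K^{i+1}/K^i$ in $Y$ and commutes with $c$ and $z$. So each
$K^{i+1}/K^i$ is free throughout this interval. Choose $y\in Y_{n_0}$ with
$a^{l-1}y\ne0$. For $i<l$, the element $a^{l-1-i}y$ is non-zero in
$K^{i+1}/K^i$, so this quotient is non-zero in all degrees of $I'$. By
Eq.\,(\ref{strict}), $\Delta Y\ge l|I'|$ on $I'$.

By (F3), the frame of $T$ on $I'$ then has growth at most
$(k-l)|I'|-\kappa$. This forces $l<k$, and the induction hypothesis gives
$r_{k-l+1}(T)=O(1)$ on $I'$. The claim follows from Eq.\,(\ref{subadd}).

\vskip2mm
{\it Step 5: conclusion.} If $m_1<n_1$, the submodule $T^+=T(m_1)$ has
codimension at most $\gamma$ in each degree, by (F5). For almost all
$\lambda$, the map $u=c-\lambda z$ is onto on $T^+$ throughout $[m_1+N,n_1]$.

The same arguments for the dual frame give $m_2\in I$ with two properties.
First, the claim of Step 4 holds for subintervals of $[m_2+N,n_1-N]$.
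Secondly, if $m_2>n_0$, there is a submodule $T^-$, of dimension at most
$\gamma$ in each degree, such that $u$ is injective on $X/T^-$ throughout
$[n_0,m_2-N]$ for almost all $\lambda$.

Put $m_3=\max\{m_1,m_2\}$ and consider the disjoint intervals
\begin{gather*}
I_1=[n_0+N,m_1-N],\qquad I_2=[m_1+N,m_3-N],\\
I_3=[m_3+N,n_1-N],
\end{gather*}
some of which may be empty. Their total length is at least $L-6N$. By
Eq.\,(\ref{reduced}), one of them is non-empty and has
$\gamma(I_i)\le k|I_i|-\kappa'$. If $i=1$ or $3$, we are done.

If $i=2$, then $m_3=m_2$. Restrict everything to $I_2$ and let
\[
\bar X=T^+/(T^+\cap T^-)\simeq(T^++T^-)/T^- .
\]
For almost all $\lambda$, the map $u$ is bijective on $\bar X$. In particular
$\Delta\bar X=0$, so the two summands of the growth are equal in any frame
with module $\bar X$. By (F3), the first description of $\bar X$ gives a
frame of growth $2(\gamma_Q+\Delta T^+)\le2\gamma_Q$. The second gives one of
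growth $2(\gamma_V-\Delta(X/T^-))\le2\gamma_V$. One of these is at most
$\gamma(I_2)$, so Step 2 gives $r_{k+1}(\bar X)=O(1)$. Since $\bar X$ is a
subquotient of $X$ and $\dim X_n-\dim\bar X_n=O(1)$, we get
$r_{k+1}(X)=O(1)$.
\epfv

\section{\bf A Lower Bound for Diagonally Implicit Methods}\label{S4}

In this section, we first cut a frame with module $P_I$ into pieces to which
Proposition \ref{Key} applies. Since integration is injective, this forces
the frame to grow quickly. We then apply the result to a method and to its
transpose.

\begin{propo}\label{growth}
Let $0<\epsilon<1$. Every frame on $[0,D]$ whose module is isomorphic to
$P_{[0,D]}$ satisfies
\[
\dim V_D\ge\tfrac23(1-\epsilon)D^{3/2}-O(D),
\]
where the implied constant depends only on $\epsilon$.
\end{propo}

\pf Choose first $k$ and then $L>k$ so large that $B=kL-\kappa_k-1$ satisfies
$B\ge2$ and
\begin{align}\label{choice}
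\frac{k+1}{(L-k)B}\le\frac1{(1-\epsilon)^2L^2}.
\end{align}
Write $\Gamma=\Gamma(k,L)$. Restrict the frame to an interval $[n_0,n_1]$ of
length $L$, and set $G=\gamma_V$. Since $\Delta X=L$, we have $G\ge L$ and
$\gamma=2G-L$.

Along an invariant complete flag, the growth increases from $0$ to $\gamma$
in steps of at most $2$. Let $R=\lfloor\gamma/B\rfloor+1$. For $0\le i<R$,
let $U^i$ be the first member of the flag whose growth $\gamma_i$ is at least
$iB$, so that $\gamma_i\le iB+1$. Set $U^R=U$. We get submodules
$0=X^0\subseteq\dots\subseteq X^R=X$.

The module of any frame has $|\Delta|$ at most the growth. So
$\Delta X^i\le\gamma_i$ and $\Delta X^i=L-\Delta(X/X^i)\le2G-\gamma_i$. The
unimodal function $\min\{x,2G-x\}$ on $[0,2G]$ has integral $G^2$ and maximum
$G$. Hence
\begin{align}\label{area}
\sum_{i<R}\Delta X^i\le R+\sum_{i<R}\min\{iB,2G-iB\}\le\frac{G^2}B+G+R .
\end{align}

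The frame in $U^{i+1}/U^i$ has growth at most $B+1$. By Proposition
\ref{Key}, $a^{k+1}$ maps a subspace of $X^{i+1}_n$ of codimension at most
$\Gamma$ into $X^i_{n+k+1}$. Since $a$ is injective on $X$, this gives
\[
\dim X^{i+1}_n-\dim X^i_n\le\Gamma+\dim X^i_{n+k+1}-\dim X^i_n .
\]
We sum over $i<R$ and over the $L-k$ degrees $n\in[n_0,n_1-k-1]$. Each
increment $\dim X^i_{m+1}-\dim X^i_m$ is non-negative and is counted at most
$k+1$ times. Since $\dim X_n>n_0$, we obtain
\[
(L-k)\,n_0\le(L-k)R\,\Gamma+(k+1)\sum_{i<R}\Delta X^i .
\]
By Eqs.\,(\ref{choice}) and (\ref{area}),
$n_0\le G^2/((1-\epsilon)L)^2+O(G)$. Therefore
\[
\dim V_{n_0+L}-\dim V_{n_0}=G\ge(1-\epsilon)L\sqrt{n_0}-O(1).
\]
Summing over $n_0=0,L,2L,\dots$ proves the proposition.
\epfv

\begin{theo}\label{Lower}
A complex diagonally implicit Runge-Kutta method of order $p$ has at least
$\big(\frac{\sqrt2}3-o(1)\big)p^{3/2}$ stages, where $o(1)$ depends only on
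$p$.
\end{theo}

\pf Let $D=\lfloor(p-1)/2\rfloor$. For $n\le D$, let $V_n\subseteq\bC^s$ be
spanned by the vectors $w(A,C)\one$ with $|w|\le n$.

Let $w$ be a linear combination of words of length at most $D$ such that
$w(A,C)\one=0$. By Lemma \ref{words}, $(a)$, the polynomial
$w(\cJ,t)1\in P_D$ is orthogonal on $[0,1]$ to $1,t,\dots,t^D$, so it is
zero. Hence $w(A,C)\one\mapsto w(\cJ,t)1$ is a well-defined linear map of
$V_n$ onto $P_n$. Let $Q_n$ be its kernel. Then $(V_n,Q_n)$ is a frame with
module $P_{[0,D]}$.

By Lemma \ref{words}, $(b)$, the vectors $w(A^\tr,1-C)b$ give in the same way
a second frame $(V'_n,Q'_n)$ with this module. Since $2D<p$, Lemma
\ref{words}, $(a)$ shows that $x^\tr y=0$ for $x\in V'_D$ and $y\in Q_D$. So
\[
s\ge\dim V'_D+\dim Q_D=\dim V'_D+\dim V_D-(D+1).
\]
Now apply Proposition \ref{growth} to both frames, and note that
$\frac43(p/2)^{3/2}=\frac{\sqrt2}3p^{3/2}$.
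\epfv

\section{\bf Explicit Methods Attaining the Lower Bound}\label{S5}

In this section, we work over $\bR$. We first show that a filtration of $P_I$
by certain small modules gives a Runge-Kutta method, with one stage for each
factor. We then construct filtrations that use about $\sqrt n$ factors per
degree near degree $n$.

\begin{defi}
A {\em string with node $\tau\in\bR$} is a module on which $a=0$ and
$c=\tau z$, and which is spanned by the elements $z^ix$ for one homogeneous
element $x$, possibly zero. The number $\cost(M)$ is the least $S$ such that,
for any finite set $\Lambda\subset\bR$, the module $M$ has a filtration of
length $S$ whose quotients are strings with distinct nodes outside $\Lambda$.
\end{defi}

Submodules and restrictions of strings are strings, and the dual of a string
with node $\tau$ is a string with node $1-\tau$. So these three operations do
not increase the cost. Choosing the nodes successively, we also get
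$\cost(M)\le\cost(M')+\cost(M/M')$.

\begin{lemma}\label{lift}
Let $\theta:P_{[q,r]}\to M$ be a homomorphism of modules on $[q,r]$, with
$S=\cost(M)<\infty$. There are a strictly lower triangular matrix $\hat A$
and a diagonal matrix $\hat C$, both of size $S$, and linear maps
$\iota:P_r\to\bR^S$ and $\pi:\bR^S\to M_r$ such that
\begin{align}\label{model}
\pi\,w(\hat A,\hat C)\,\iota\phi=\theta_r\big(w(\cJ,t)\phi\big)
\end{align}
whenever $\phi\in P_n$, $n\ge q$ and $n+|w|\le r$.
\end{lemma}

\pf Take a filtration $M=M^1\supseteq\dots\supseteq M^{S+1}=0$ by strings
with distinct nodes $\tau_j$. Let $x_j\in M^j$, of degree $\nu_j$, generate
$M^j/M^{j+1}$. Let $W_n\subseteq\bR^S$ be spanned by the basis vectors $e_j$
with $\nu_j\le n$, and define a surjection $\pi_n:W_n\to M_n$ by
$\pi_ne_j=z^{n-\nu_j}x_j$.

If $\nu_j<r$, then $ax_j$ and $(c-\tau_jz)x_j$ lie in $M^{j+1}$. So they have
preimages under $\pi_{\nu_j+1}$ involving only the $e_i$ with $i>j$. We take
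these preimages as $\hat Ae_j$ and $(\hat C-\tau_j)e_j$. If $\nu_j=r$, we set
both to be zero. Then, on $W_n$ with $n<r$,
\[
\pi_{n+1}\hat A=a\pi_n,\qquad\pi_{n+1}\hat C=c\pi_n,\qquad\pi_{n+1}=z\pi_n .
\]
For $i\le r$ and $n=\max\{i,q\}$, choose $\iota t^i\in W_n$ with
$\pi_n\iota t^i=\theta_nt^i$. Then Eq.\,(\ref{model}) holds with $\pi=\pi_r$.
Finally, $\hat C$ is lower triangular with distinct eigenvalues. So a lower
triangular change of basis makes it diagonal and keeps $\hat A$ strictly
lower triangular.
\epfv

Let $f$ and $y(t)$ be as in Theorem \ref{Butcher}, and set $F(t)=f(y(t))$. We
say that explicit stages $F_1,\dots,F_s$ have {\it accuracy $q$} if there are
$\beta_j\in P_{q-1}$ such that $\sum_j\beta_j(t)F_j\equiv F(t)\pmod{h^q}$ for
all $f$ and $y_0$. The single stage $f(y_0)$ has accuracy $1$. Linear maps
such as $\iota$, $\pi$ and $\theta_r$ are applied to vector-valued series in
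$h$ coefficient by coefficient.

\begin{propo}\label{Newton}
Suppose given explicit stages of accuracy $q\ge1$. Let $q\le r\le2q+1$, and
let $\theta$ and $M$ be as in Lemma \ref{lift}. One can append
$r+1+\cost(M)$ explicit stages and find $\beta'_j\in M_r$ such that, for all
$f$ and $y_0$,
\[
\sum_j\beta'_jF_j\equiv\theta_r(F)\pmod{h^{r+1}}.
\]
In particular, for $M=P_{[q,r]}$ and $\theta=\mathrm{id}$, we reach accuracy
$r+1$.
\end{propo}

\pf Congruences are modulo $h^{r+1}$. Let $\cR$ be the ring of series
$\sum_nh^n\phi_n$ with $\phi_n\in P_n$. Set
\[
v=\sum_j\beta_jF_j,\qquad\bar y=y_0+h\cJ v,\qquad\varepsilon=F-v=O(h^q).
\]
All three have entries in $\cR$, and so do $f(\bar y)$ and the Jacobian
matrix $f'(\bar y)$. Hence we can write
\begin{align}\label{special}
hf'(\bar y(t))=\xi(t)=\sum_{m\ge1}t^{m-1}\Xi_m
\end{align}
with matrices $\Xi_m=O(h^m)$. This is a specialization of $\cNsf$.

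First, we append the stages $f(\bar y(\tau))$ for $r+1$ distinct real numbers
$\tau$. Let $\bar F(t)$ be their interpolating polynomial of degree at most
$r$. Then $\bar F\equiv f(\bar y)$. So the residual $\rho=\bar F-v$ has the
form $\sum_{n\ge q}h^n\rho_n$, with entries of $\rho_n$ in $P_{\min\{n,r\}}$.
Since $y=\bar y+h\cJ\varepsilon$ and $2q+2\ge r+1$, Taylor's formula gives
\begin{align}\label{lin1}
\varepsilon\equiv\rho+\xi(t)\cJ\varepsilon .
\end{align}

Next, take $\hat A$, $\hat C=\operatorname{diag}(\tau_i)$, $\iota$ and $\pi$
from Lemma \ref{lift}. For $i=1,\dots,S$, define
\[
\hat F_i=f\Big(\bar y(\tau_i)+h\sum_{j<i}\hat a_{ij}\hat\varepsilon_j\Big),
\qquad\hat\varepsilon_i=(\iota\rho)_i+\hat F_i-\bar F(\tau_i).
\]
Each $\hat\varepsilon_i$ is a linear combination of $\hat F_i$ and earlier
stages, with coefficients independent of $f$, $y_0$ and $h$. So the
$\hat F_i$ are explicit stages. By induction on $i$, we have
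$\hat\varepsilon_i=O(h^q)$, and Taylor's formula gives
\begin{align}\label{lin2}
\hat\varepsilon\equiv\iota\rho+\xi(\hat C)\hat A\hat\varepsilon .
\end{align}

For a composition $\bm=(m_1,\dots,m_l)$ with $l\ge0$, let
$\Xi^\bm=\Xi_{m_1}\cdots\Xi_{m_l}$ and $w_\bm=c^{m_1-1}a\cdots c^{m_l-1}a$.
Iterating Eqs.\,(\ref{lin1}) and (\ref{lin2}), we get
\[
\varepsilon\equiv\sum_{\bm,n}h^n\,\Xi^\bm w_\bm(\cJ,t)\rho_n,\qquad
\hat\varepsilon\equiv\sum_{\bm,n}h^n\,\Xi^\bm w_\bm(\hat A,\hat C)\iota\rho_n.
\]
Since $\Xi^\bm=O(h^{|w_\bm|})$, only terms with $n+|w_\bm|\le r$ matter. By
Eq.\,(\ref{model}), $\pi\hat\varepsilon\equiv\theta_r\varepsilon$. So
$\theta_rv+\pi\hat\varepsilon$ is the required combination.
\epfv

It remains to estimate the cost of $P_{[q,r]}$. Fix an integer $\delta\ge2$
and set $m=2\delta-2$. Let $H=\bR[x]/(x^{\delta^2})$, and let
$E=x\frac d{dx}$ act on $H$. The positivity in the next lemma is what will
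make the nodes real.

\begin{lemma}\label{moments}
There are $g\in H$, $\ell\in H^*$ and real numbers $\mu_0,\dots,\mu_m$ such
that the matrix $(\mu_{i+j})_{0\le i,j<\delta}$ is positive definite and
\begin{align}\label{jet}
\ell(x^rE^jg)=\begin{cases}0,&\text{if } r+j<m,\\
\mu_j,&\text{if } r+j=m.\end{cases}
\end{align}
\end{lemma}

\pf Write $g=\sum g_ix^i$ and $\ell_i=\ell(x^i)$. Divide the indices
$0\le i<\delta^2$ into the blocks $[k^2,k^2+2k]$ with $0\le k<\delta$, and
let $k(i)$ be the number of the block containing $i$. We introduce a
parameter $\eta$ and replace the left side of Eq.\,(\ref{jet}) by
\begin{align}\label{deformed}
\sum_{0\le i<\delta^2-r}\eta^{k(i+r)-k(i)}\,\ell_{i+r}\,g_i\,i^j,
\end{align}
where $0^0=1$. A solution of this system with $\eta\ne0$ gives the solution
$\eta^{k(i)}\ell_i$, $\eta^{-k(i)}g_i$ of Eq.\,(\ref{jet}). We fix
$g_{k^2}=1$ for all $k$. By the implicit function theorem, it is enough to
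find, for $\eta=0$, a real solution with invertible Jacobian matrix in the
remaining unknowns.

For $\eta=0$, only the terms with $i$ and $i+r$ in the same block survive.
Give the {\it level} $r$ to the unknowns
\[
\ell_{k^2+r}\quad(2k\ge r)\qquad\text{and}\qquad g_{k^2+2k-r}\quad(2k>r).
\]
Each unknown has exactly one level, and $m-r+1$ of them have level $r$.

For fixed $r$, the $m-r+1$ equations involve only unknowns of level at least
$r$. Those of level $r$ occur only in the terms $i=k^2$ and $i=k^2+2k-r$ of
Eq.\,(\ref{deformed}), and they occur linearly. Their coefficient matrix is
the Vandermonde matrix of these distinct numbers $i$, with its columns
multiplied by $1$ and by $\ell_{k^2+2k}$, respectively. It is invertible if
$\ell_{k^2+2k}\ne0$ for all $k$ with $2k>r$.

We now solve for $r=m,m-1,\dots,0$ in turn, choosing $\mu_{m-r}$ at step $r$.
For odd $r$ we take $\mu_{m-r}=0$. For $r=2k$, the unknown $\ell_{k^2+2k}$ is
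an affine function of $\mu_{m-r}$. It is not constant, because its slope is
the leading coefficient of a Lagrange basis polynomial. So, if $\mu_{m-r}$ is
large enough, then $\ell_{k^2+2k}\ne0$ and the Hankel matrix of
$\mu_0,\dots,\mu_{m-r}$ is positive definite.

At the solution obtained in this way, the Jacobian matrix is block triangular
with respect to the levels, and its diagonal blocks are invertible.
\epfv

\begin{lemma}\label{band}
If $0\le q\le r<\delta^2$, then $\cost(P_{[q,r]})\le\delta(r-q+2\delta)$.
\end{lemma}

\pf Take $g$, $\ell$ and $\mu_j$ from Lemma \ref{moments}. Let
$G_l\subseteq H$ be spanned by the $x^iE^jg$ with $i+j\le l$; thus $G_l=0$
for $l<0$. Since $Ex=xE+x$, both $x$ and $E$ map $G_l$ into $G_{l+1}$, and
$\bar G=\bigoplus_lG_l/G_{l-1}$ is a graded quotient of the commutative ring
$\bR[x,E]$.

By Eq.\,(\ref{jet}), $\ell$ induces a functional on $\bar G_m$, hence
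pairings $\bar G_l\times\bar G_{m-l}\to\bR$ for $0\le l\le m$. On monomials,
such a pairing has the matrix $(\mu_{i+j})_{i\le l,\,j\le m-l}$, of rank
$\min\{l,m-l\}+1$. These ranks add up to $\delta^2=\dim H$. Therefore $G_m=H$
and all the pairings are perfect.

Set $\mu_{m+1}=0$, and let $\omega_0,\dots,\omega_\delta$ be the monic
orthogonal polynomials for the moments $\mu_j$. By the three-term recurrence,
$\omega_\delta$ and $\omega_{\delta-1}$ are coprime. Moreover, for real
$\lambda$, the polynomial $\omega=\omega_\delta-\lambda\omega_{\delta-1}$ is
the characteristic polynomial of a real symmetric tridiagonal matrix with
non-zero off-diagonal entries. So $\omega$ has distinct real zeros
$\tau_1,\dots,\tau_\delta$, and they avoid any given finite set for almost
all $\lambda$.

Since $\omega$ is orthogonal to all polynomials of degree at most $\delta-2$,
the element $\prod_i(E-\tau_ix)$ pairs to zero with $\bar G_{m-\delta}$. So
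it is zero in $\bar G$. Make $\bar G$ a module by $a=0$, $c=-E$ and $z=x$.
The ideals generated by the partial products $\prod_{i<j}(E-\tau_ix)$ filter
it by strings with nodes $-\tau_j$. Hence $\cost(\bar G)\le\delta$.

Now define a module $B$ on $[q,r]$ by $B_n=H$, with
\[
a=1,\qquad c=n+1-E,\qquad z=x\qquad\text{on }B_n .
\]
The maps $P_n\to B_n$, $t^i/i!\mapsto x^{n-i}$, are injective and commute
with $a,c,z$. So it is enough to bound $\cost(B)$. The submodules
$B^k_n=G_{n-k}$ decrease with $k$. We have $B^k=B$ for $k\le q-m$, and
$B^k=0$ for $k>r$. Each $B^k/B^{k+1}$ is a restriction of $\bar G$, with its
degrees shifted by $k$. There are $r-q+m+1$ of these quotients, which proves
the lemma.
\epfv

\begin{corol}\label{cost}
For $0\le q<R$, we have
\[
\cost(P_{[q,R-1]})\le\tfrac23\big(R^{3/2}-q^{3/2}\big)+O(R^{5/4}).
\]
\end{corol}

\pf Cut $[q,R-1]$ into $O(R^{1/4})$ intervals $[n,n'-1]$ with
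$n'-n\le\lceil R^{3/4}\rceil$. The modules $P_{[n,n'-1]}$, extended by zero,
are the quotients of a filtration of $P_{[q,R-1]}$. By Lemma \ref{band} with
$\delta=\lceil\sqrt{n'}\,\rceil+1$, each of them has cost at most
$(n'-n)\sqrt{n'}+O(R)$. The first terms form a Riemann sum, which exceeds
$\int_q^R\sqrt x\,dx$ by at most $\lceil R^{3/4}\rceil\sqrt R$.
\epfv

We are now ready for the main result of this paper.

\begin{theo}\label{Main}
The least number of stages of a real explicit Runge-Kutta method of order $p$
satisfies
\[
\Big(\frac{\sqrt2}3-o(1)\Big)p^{3/2}\le s(p)\le
\frac{\sqrt2}3\,p^{3/2}+O(p^{5/4}).
\]
The same estimates hold if complex coefficients or diagonally implicit
methods are allowed.
\end{theo}

\pf By Theorem \ref{Lower}, only the upper bound for $s(p)$ remains.

Given $q\ge1$, set $q_0=q$ and $q_{i+1}=\lfloor q_i/2\rfloor$, stopping at
$1$. Proposition \ref{Newton} raises the accuracy from $q_{i+1}$ to $q_i$
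with $q_i+\cost(P_{[q_{i+1},q_i-1]})$ new stages. By Corollary \ref{cost},
accuracy $q$ is therefore reached with at most
\begin{align}\label{dense}
\tfrac23q^{3/2}+O(q^{5/4})
\end{align}
stages.

Let $p\ge2$, $q=\lfloor p/2\rfloor$ and $r=p-1$. Let $M$ be the dual of
$P_{[0,r-q]}$, with degrees shifted so that $M_n=(P_{r-n})^*$ for
$n\in[q,r]$. By Eq.\,(\ref{adjoint}), $\theta\phi=\langle\phi,\cdot\,\rangle$
defines a homomorphism $P_{[q,r]}\to M$. Here $M_r=\bR$ and
$\theta_r\phi=\int_0^1\phi$. Also,
\[
\cost(M)\le\cost(P_{[0,r-q]})\le\tfrac23(p-q)^{3/2}+O(p^{5/4}).
\]
Starting from accuracy $q$, Proposition \ref{Newton} gives $p+\cost(M)$
further stages and real weights $b_j$ with
$\sum_jb_jF_j\equiv\int_0^1F\pmod{h^p}$. By Theorem \ref{Butcher}, the
resulting method has order $p$. Its number of stages is at most
\[
\tfrac23q^{3/2}+\tfrac23(p-q)^{3/2}+O(p^{5/4})
=\tfrac{\sqrt2}3p^{3/2}+O(p^{5/4}).
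\]
\epfv

A {\it continuous} explicit method of order $p$ approximates $y(t)$ up to
$O(h^{p+1})$ for all $t\in[0,1]$, using weights that are polynomials in $t$.
Differentiating the weights and discarding the terms of degree at least $p$,
we see that this amounts to stages of accuracy $p$.

\begin{corol}\label{Cont}
The least number of stages of a continuous explicit Runge-Kutta method of
order $p$ is asymptotic to $\frac23p^{3/2}$.
\end{corol}

\pf The upper bound is Eq.\,(\ref{dense}). Conversely, suppose the stages
have accuracy $p$. By Theorem \ref{Butcher} and the proof of Lemma
\ref{words}, the linear map $e_j\mapsto\beta_j$ sends $w(A,C)\one$ to
$w(\cJ,t)1$ whenever $|w|<p$. So the first frame in the proof of Theorem
\ref{Lower} is defined with $D=p-1$, and Proposition \ref{growth} applies.
\epfv

We close with two remarks.

\begin{rema}
The construction controls only the number of stages. It gives no bound on the
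coefficients, and the nodes need not lie in $[0,1]$. We make no claim about
the stability or the practical efficiency of these methods.
\end{rema}

\begin{rema}
For $p=1,\dots,8$, the numbers $\lceil\frac{\sqrt2}3p^{3/2}\rceil$ are
$1,2,3,4,6,7,9,11$, which are exactly the values of $s(p)$. For $p=10$ the
formula gives $15$, the number of stages in \cite{St}. Our arguments are
asymptotic and do not explain this agreement.
\end{rema}

\end{document}
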